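\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\ff}{\mathcal F}\newcommand{\aaa}{\mathcal A}
\newcommand{\hh}{\mathcal H}\newcommand{\ee}{\mathcal E}
\newcommand{\LL}{\mathcal L}\newcommand{\bb}{\mathcal B}
\DeclareMathOperator{\E}{E}\DeclareMathOperator{\Var}{Var}\DeclareMathOperator{\Cov}{Cov}
\newtheorem*{thm*}{Theorem}
\newtheorem{thm}{Theorem}
\newtheorem{gypo}{Conjecture}
\newtheorem{lem}[thm]{Lemma}\newtheorem{cla}[thm]{Claim}
\newtheorem{cor}[thm]{Corollary}\newtheorem{prop}[thm]{Proposition}

\title{The Erd\H os Matching Conjecture and its Hilton--Milner version for $n\ge Ck$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
The Erd\H os Matching Conjecture predicts the largest size of a family of $k$-subsets of $[n]$ without $s+1$ pairwise disjoint members. Frankl and Kupavskii conjectured a Hilton--Milner-type strengthening and proved it for $n\ge(2+o(1))sk$. Chi, Sun and Wang recently settled both problems for $s\ge s_0(k)$.

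We prove both conjectures for all $k\ge3$ and all $n\ge k(s+1)$ as soon as $s$ exceeds an absolute constant. More generally, we prove them whenever $n/k$ exceeds an absolute constant.
\end{abstract}
\maketitle

\section{Introduction}

Write $[n]:=\{1,\ldots,n\}$ and let $\ff\subset\binom{[n]}k$. A \emph{$t$-matching} is a collection of $t$ pairwise disjoint sets. The largest $t$ for which $\ff$ contains one is denoted by $\nu(\ff)$. The smallest size of a set meeting all members of $\ff$ is denoted by $\tau(\ff)$. The \emph{density} of $\ff$ is $\mu(\ff):=|\ff|/\binom nk$. For $n\ge k(s+1)$ and $i\in[k]$ put
$$\aaa_i:=\Bigl\{A\in\binom{[n]}k:|A\cap[(s+1)i-1]|\ge i\Bigr\}.$$
We call $\aaa_1$ the \emph{cover} and $\aaa_k$ the \emph{clique}.

\begin{gypo}[Erd\H os \cite{E}]\label{emc}
If $n\ge k(s+1)$ and $\nu(\ff)\le s$, then $|\ff|\le\max\{|\aaa_1|,|\aaa_k|\}$.
\end{gypo}

The case $s=1$ is the Erd\H os--Ko--Rado theorem, and the cases $k=2,3$ are settled in \cite{EG,F17}. Frankl \cite{F13} proved the conjecture for $n\ge(2s+1)k-s$. Frankl and Kupavskii \cite{FK22} proved it for $n\ge\frac53sk-\frac23s$ and $s$ larger than an absolute constant. At the other end, Kolupaev and Kupavskii \cite{KK} treated $n<(k+\frac1{100k})(s+1)$ for $s>101k^3$. Cao, Liu and Zhang \cite{CLZ} reached $n\ge(k+0.6)s$ for fixed $k\ge5$ and large $s$. The closest result to ours is the following.

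\begin{thm*}[Chi, Sun and Wang \cite{CSW}]
Fix $k\ge3$. Conjecture~\ref{emc} holds for $s\ge s_0(k)$. Moreover, let $s\to\infty$ with $n\ge k(s+1)$ and $n/s$ bounded. If $\nu(\ff)\le s$ and $|\ff|\ge\max\{|\aaa_1|,|\aaa_k|\}-o(n^k)$, then $\ff$ differs in $o(n^k)$ members from a copy of $\aaa_1$ or of $\aaa_k$.
\end{thm*}

A proof of the whole conjecture was announced in \cite{Mi}. The later paper \cite{CSW} regards the conjecture as open, and we do not use \cite{Mi}.

\subsection{The Hilton--Milner-type problem}
Let $\hh=\hh^{(k)}(n,s)$ consist of $[s+1,s+k]$, the $k$-sets meeting $[s-1]$, and the $k$-sets that contain $s$ and meet $[s+1,s+k]$. Then $\nu(\hh)=s<\tau(\hh)$ and
$$|\hh|=|\aaa_1|-\binom{n-s-k}{k-1}+1 .$$

\begin{thm*}[Hilton and Milner \cite{HM}]
If $n>2k$ and $\nu(\ff)=1<\tau(\ff)$, then $|\ff|\le|\hh^{(k)}(n,1)|$.
\end{thm*}

\begin{gypo}[Frankl and Kupavskii \cite{FK19}]\label{fk}
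If $n\ge k(s+1)$ and $\nu(\ff)=s<\tau(\ff)$, then $|\ff|\le\max\{|\hh|,|\aaa_2|,\ldots,|\aaa_k|\}$.
\end{gypo}

Bollob\'as, Daykin and Erd\H os \cite{BDE} proved this for $n>2k^3s$. In \cite{FK19} it is proved for $k\ge3$ and $n\ge(2+o(1))sk$, where $o(1)$ depends on $s$ only. In \cite{CSW} the problem is solved for fixed $k\ge3$ and sufficiently large $s$. Our main result requires no relation between $s$ and $k$.

\begin{thm}\label{main}
There is an absolute constant $C$ with the following property. Let $k\ge3$, $s\ge1$ and $n\ge k\max\{s+1,C\}$. If $\ff\subset\binom{[n]}k$ and $\nu(\ff)\le s<\tau(\ff)$, then
$$|\ff|\le\max\{|\hh|,|\aaa_k|\}.$$
\end{thm}

The bound is attained by $\hh$ or $\aaa_k$. Since $|\hh|\le|\aaa_1|$, and $\tau(\ff)\le s$ implies $|\ff|\le|\aaa_1|$, we obtain the following.

\begin{cor}
Conjectures~\ref{emc} and~\ref{fk} hold for $k\ge3$ whenever $n\ge Ck$. In particular, if $s\ge C$, they hold for all $k\ge3$ and all $n\ge k(s+1)$.
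\end{cor}

Recall that the shift $S_{ij}$, $i<j$, replaces $j$ by $i$ in every member for which this produces a $k$-set not yet in the family. It preserves the size and does not increase $\nu$. A family invariant under all shifts is \emph{shifted}. Put
$$r:=s+1,\qquad \delta_0:=-\log(1-1/e)=0.45867\ldots$$
When $k$ and $s$ are both large, the cover overtakes the clique near $n=kr+\delta_0r$, where both have density about $1-1/e$. Theorem~\ref{main} rests on a stability result at this point, with no restriction on the relative growth of $k$ and $s$.

\begin{thm}\label{stab}
Let $k,s\to\infty$ and $n=kr+\lfloor\delta_0r\rfloor$. Consider a sequence of shifted families $\ff\subset\binom{[n]}k$ with $\nu(\ff)\le s$ and $\mu(\ff)\ge1-1/e-o(1)$. Then along a subsequence
\begin{equation}\label{dich}
\mu(\ff\setminus\aaa_1)\to0\qquad\text{or}\qquad\mu(\ff\setminus\aaa_k)\to0 .
\end{equation}
\end{thm}

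In particular, a family with these parameters and $\nu(\ff)\le s$ has density at most $1-1/e+o(1)$.

Section~\ref{sec2} deduces Theorem~\ref{main} from Theorem~\ref{stab}. Section~\ref{sec3} reduces Theorem~\ref{stab} to an inequality for sums of Poisson variables, which is proved in Section~\ref{sec4}. The theorem of Chi, Sun and Wang is used only for bounded $k$.

All asymptotic notation refers to sequences of parameters, and we pass to subsequences freely. We write $A(m):=|A\cap[m]|$. The following facts about a shifted family $\ff$ are standard.
\begin{itemize}
\item[(S1)] Among sets of a given size, an initial segment contains the most members of $\ff$, and a final segment the fewest.
\item[(S2)] The proportion of members of $\ff$ among the $k$-sets with largest element $m$ is non-increasing in $m$. Hence so is the density of $\ff$ on $[m]$.
\item[(S3)] If $A_1,\ldots,A_r\in\ff$ satisfy $\sum_iA_i(m)\le m$ for all $m$, then $\nu(\ff)\ge r$.
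\end{itemize}
To see (S3), list the $kr$ elements in increasing order with multiplicity. The $j$-th of them is at least $j$, and we replace it by $j$.

\section{Proof of Theorem \ref{main}}\label{sec2}

\subsection{Random matchings and random subsets}
All random matchings and subsets are uniform.

\begin{thm*}[Frankl and Kupavskii \cite{FK22}]
Let $\LL\subset\binom X\ell$ and $|X|\ge\ell t$. The number $Z$ of members of $\LL$ in a random $t$-matching satisfies
\begin{equation}\label{conc}
\Pr\bigl[|Z-\mu(\LL)t|\ge2\beta\sqrt t\bigr]\le2e^{-\beta^2/2}\qquad(\beta>0).
\end{equation}
\end{thm*}

We also use the trivial bound, valid for any random variable $Z\in\{0,\ldots,t\}$ and any integer $x\ge1$,
\begin{equation}\label{triv}
\Pr[Z\ge x]\ge(\E Z-x+1)/t .
\end{equation}
Suppose that with probability at least $\pi$ a random $t$-matching contains an $x$-matching of some kind. Then the unions of the $x$-matchings of this kind form a family of density at least $\pi/\binom tx$. Note that $\binom tx=e^{o(r)}$ when $t=O(r)$ and $x=o(r)$.

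\begin{lem}\label{compl}
Let $r\to\infty$, $t=r-o(r)$, $\ell\ge2$ and $|X|-u\ge(\ell+\frac14)t$. Suppose that $\LL\subset\binom X\ell$ has density at least $0.85$ and $\mathcal U\subset\binom Xu$ has density $e^{-o(r)}$. Then, for large $r$, some $U\in\mathcal U$ is disjoint from some $t$-matching in $\LL$.
\end{lem}

\begin{proof}
We first show that density $0.8$ on at least $(\ell+\frac14)t$ points forces a $t$-matching. By averaging and shifting, we may assume that the family is shifted and has $\lceil(\ell+\frac14)t\rceil$ points. For bounded $\ell$ use Conjecture~\ref{emc}, which holds by \cite{EG,CSW}: both the cover and the clique have density at most $(8/9)^2+o(1)<0.8$. For $\ell\to\infty$ add isolated points to reach $\ell t+\lfloor\delta_0t\rfloor$ points. The density becomes at least $0.8e^{1/4-\delta_0}-o(1)>0.64$, and Theorem~\ref{stab} applies.

Now take a random $u$-set $U$ and a random $t$-matching in $X\setminus U$. The latter is a random $t$-matching in $X$. If $\LL$ has density less than $0.8$ on $X\setminus U$, then with conditional probability at least $1/41$ the matching has at most $0.82t$ members in $\LL$. By \eqref{conc}, such sets $U$ have density $e^{-\Omega(r)}$. So some $U\in\mathcal U$ is not among them.
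\end{proof}

The \emph{link} of $w$ in $\ee\subset\binom Xk$ is $\{B\in\binom{X\setminus\{w\}}{k-1}:B\cup\{w\}\in\ee\}$.

\begin{lem}\label{var}
Let $\ee\subset\binom Xk$ have density $\gamma$, where $N:=|X|\ge2k$. For a random $v$-subset $V\subset X$, $v\ge k$, let $f$ be the density of $\ee$ on $V$. Put $\omega:=\frac{k(N-v)}{v(N-k)}$. Then $\Var f\le\gamma\omega$. If all links have density at most $\alpha$, then $\Var f\le\gamma\omega(3\alpha^{1/4}+\omega)$.
\end{lem}

\begin{proof}
Averaging over the $k$-subsets of $V$ multiplies the squared norm of the $j$-th Johnson component of $1_\ee$ by $\prod_{i<j}\frac{(k-i)(N-v-i)}{(v-i)(N-k-i)}$. This factor is at most $\omega^j$, which gives the first bound.

For the second bound it suffices to show that the first component $h$ has $W:=\E h^2\le3\alpha^{1/4}\gamma$. We have $h(A)=\sum_{w\in A}c_w$ with $c_w=(\alpha_w-\gamma)\frac{N-1}{N-k}$, where $\alpha_w$ is the density of the link of $w$. Thus $\sum c_w=0$, $|c_w|\le2\alpha$ and $\frac kN\sum c_w^2\le2W$. Sampling with replacement can only increase the fourth moment \cite{Ho}, so $\E h^4\le8\alpha^2W+12W^2$. H\"older's inequality gives
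$$W^4=(\E1_\ee h)^4\le\gamma^3(8\alpha^2W+12W^2).$$
Since $W\le\gamma\le\alpha\le1$, we get $(W/\gamma)^4\le20\alpha$.
\end{proof}

\subsection{Reduction to two cases}
Suppose that Theorem~\ref{main} is false, and take a sequence of counterexamples with $n/k\to\infty$. We use the bounds
\begin{equation}\label{dens}
1-e^{-sk/n}\le\mu(\aaa_1)\le1-\bigl(1-\tfrac1k\bigr)^k\le\tfrac{19}{27},\qquad
\bigl(1-\tfrac1r\bigr)^{n-kr+1}\le\mu(\aaa_k)\le\bigl(\tfrac{kr}n\bigr)^k,
\end{equation}
and $\mu(\hh)=\mu(\aaa_1)-o(1)$.

As long as $n+1\ge(k+1)(r+1)$, add a new point with all $k$-sets through it, and increase $s$ by one. This preserves $\nu\le s<\tau$ and $|\ff|>|\hh|$. If a point was added, then at the end $n\ge(k+1)r$ and $sk/n\ge\frac34-o(1)$, so $|\hh|>|\aaa_k|$ by \eqref{dens}. We may therefore assume that
$$r\to\infty,\qquad kr\le n<(k+1)(r+1),\qquad|\ff|>\max\{|\hh|,|\aaa_k|\}.$$

Next we make $\ff$ shifted, starting as in \cite{FK19}. A shift decreases $\tau$ by at most one. Shift until $\ff$ is shifted or $\tau(\ff)=s+1$. In the latter case relabel the points so that $[s+1]$ meets all members, and perform all shifts inside $[s+2,n]$. Then $\{i\}\cup[s+2,s+k]\in\ff$ for every $i\le s+1$. Add all $k$-sets with at least two elements in $[s+1]$, which keeps $\nu\le s$. Now $\ff\supset\binom{[s+k]}k$. This subfamily has $\tau=s+1$ and survives all shifts, so we can finish the shifting.

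We claim that \eqref{dich} holds. For bounded $k$ this follows from the theorem of Chi, Sun and Wang and (S1). Let $k\to\infty$, put $n^*:=kr+\lfloor\delta_0r\rfloor$, and regard $\ff^*:=\ff\cap\binom{[n^*]}k$ as a family on $[n^*]$. Its density is at least $1-1/e-o(1)$. For $n\le n^*$ this follows from $|\ff|>|\aaa_k|$, and for $n>n^*$ from $|\ff|>|\hh|$ and (S2). So $\ff^*$ satisfies \eqref{dich} by Theorem~\ref{stab}.

If $n\le n^*$, the claim follows because $\binom{n^*}k=O(\binom nk)$. If $n>n^*$, apply (S2) to the members of $\ff$ inside $[s+1,n]$ in the first case of \eqref{dich}, and to $\ff$ itself in the second.

\subsection{The case of $\ff$ close to the cover}
Here $\mu(\aaa_1)\ge\mu(\aaa_k)-o(1)$. As $e^{-0.3}>19/27$, \eqref{dens} gives $n-kr\ge0.3r$.

Put $X:=[s+1,n]$ and $N:=|X|$. The family $\ee:=\ff\cap\binom Xk$ is non-empty and has density $\gamma=o(1)$ on $X$. Following \cite{F13}, consider the nested families
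$$\LL_i:=\Bigl\{B\in\binom X{k-1}:B\cup\{i\}\in\ff\Bigr\},\qquad\LL_1\supset\ldots\supset\LL_s.$$
Define
$$g_i:=1-\mu(\LL_i),\qquad\Lambda:=\binom N{k-1}\sum_{i=1}^sg_i,\qquad Q:=\binom{N-k}{k-1},\qquad q:=Q\Big/\binom N{k-1}.$$
Since $|\hh|<|\ff|\le|\aaa_1|-\Lambda+|\ee|$, we have
\begin{equation}\label{cex}
\Lambda<Q+|\ee|-1 .
\end{equation}
We repeatedly use the following consequence of $\nu(\ff)<r$.
\begin{itemize}
\item[$(*)$] If $x$ disjoint members of $\ff$ avoid $[r-x]$, then no $(r-x)$-matching in $\LL_{r-x}$ is disjoint from them.
\end{itemize}
For $x=o(r)$ we have $N-xk\ge(k-\frac34)(r-x)$. So Lemma~\ref{compl} is available in this situation, with $\ell=k-1$ and $t=r-x$.

In particular, for each $E\in\ee$ more than $15\%$ of the $(k-1)$-subsets of $X\setminus E$ are missing from $\LL_s$. Let $B\in\binom X{k-1}$ be random and let $f$ be the density of $\ee$ on $X\setminus B$. Then
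$$0.15\gamma\le\E[f1_{B\notin\LL_s}]\le\gamma g_s+\sqrt{g_s\Var f}.$$
If $\gamma=o(1/r)$, then all links in $\ee$ have density at most $\gamma N/k=o(1)$. Lemma~\ref{var}, with $\omega=O(r^{-2})$, then gives $\Var f=o(\gamma/r^2)$. Hence
\begin{equation}\label{spec}
\text{if }\gamma=o(1/r),\text{ then either }g_s\ge0.1\text{ or }g_s/(r^2\gamma)\to\infty .
\end{equation}

\begin{cla}
$|\ee|=o(\Lambda)$.
\end{cla}

\begin{proof}
Otherwise $\sum g_i\le K\gamma r$ for a constant $K$. By \eqref{spec}, $\gamma r$ is bounded away from $0$. Put $x:=\lceil10K\gamma r\rceil=O(\gamma r)=o(r)$, so that $g_{r-x}\le0.1$. Let $\LL^+$ be the link of $s+1$ in $\ee$ and let $\alpha$ be its density. By shiftedness, this is the largest link.

Suppose that $\alpha$ is bounded away from $0$, and apply \eqref{triv} to a random $r$-matching of $(k-1)$-sets in $X\setminus\{s+1\}$. The unions of $x$-matchings in $\LL^+$ then have density $e^{-o(r)}$. Each such matching extends, by the points $r-x+1,\ldots,r$, to $x$ disjoint members of $\ff$. As $\LL_{r-x}$ has density at least $0.9-o(1)$ on $X\setminus\{s+1\}$, Lemma~\ref{compl} contradicts $(*)$.

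Suppose that $\alpha\to0$. Fix a large integer $j$, and call a $jk$-set \emph{good} if $\ee$ has density at least $\gamma/2$ on it. By Lemma~\ref{var} with $\omega\le1/j$, the density $f$ on a random $jk$-set satisfies $\E f^2\le2\gamma/j^2$. By the Paley--Zygmund inequality, this set is good with probability at least $\gamma j^2/8$.

Take $t:=\lfloor N/(jk)\rfloor\ge r/(2j)$ disjoint random $jk$-sets. The expected number of good ones is at least $\gamma rj/16$, which is at least $x$ if $j$ is large enough. Choose a random $k$-subset in each of the first $x$ sets. This gives a random $x$-matching, and by \eqref{triv} it lies in $\ee$ with probability at least
$$(\gamma/2)^x\Big/\Bigl(t\binom tx\Bigr)=e^{-o(r)}.$$
Here we used $x\log(2/\gamma)=O(r\gamma\log(2/\gamma))=o(r)$. Again Lemma~\ref{compl} contradicts $(*)$.
\end{proof}

Together with \eqref{cex}, the claim gives
\begin{equation}\label{tight}
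\Lambda\le(1+o(1))Q,\qquad\gamma=o(1/r).
\end{equation}

\begin{cla}\label{sparse}
For every $E\in\ee$, the density of $\LL_s$ on $X\setminus E$ is less than $r^{-2}$.
\end{cla}

\begin{proof}
Let $1-g_i'$ be the density of $\LL_i$ on $X\setminus E$. By \eqref{tight}, $\sum g_i'\le1+o(1)$. Suppose that $1-g'_s\ge r^{-2}$. Apply Lemma~\ref{compl} on $X\setminus E$, with $\mathcal U$ the members of $\LL_s$ inside $X\setminus E$. By $(*)$ with $x=2$ we get $g'_{s-1}>0.15$, and so $1-g_s'\ge0.15-o(1)$.

Now, by \eqref{triv}, the unions of $10$-matchings in $\LL_s$ have density $e^{-o(r)}$ on $X\setminus E$. By $(*)$ with $x=11$ we get $g'_{s-10}>0.15$. Thus $\sum g_i'>1.65$, a contradiction.
\end{proof}

Fix $E\in\ee$ and take a random ordered $s$-matching $B_1,\ldots,B_s$ of $(k-1)$-sets in $X\setminus E$. Some $B_i$ is always missing from $\LL_i$. So the sets disjoint from $E$ contribute at least $Q$ to $\Lambda$.

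By \eqref{cex} there is another member $E'\in\ee$. Take $w\in E\setminus E'$. The number of $(k-1)$-sets that contain $w$ and avoid $E'$ is $\Omega(Q/r)$. They all meet $E$, and by Claim~\ref{sparse} at most $Q/r^2$ of them lie in $\LL_s$. Hence $\Lambda\ge Q+\Omega(Q/r)$. By \eqref{cex}, $|\ee|=\Omega(Q/r)$, that is, $\gamma=\Omega(q/r^2)$. Since $g_s\le(1+o(1))q$, \eqref{spec} now gives $q\ge0.09$. Therefore $k^2=O(N)$.

If the members of $\ff$ inside $[s,n]$ pairwise intersect, then the Hilton--Milner theorem applies to them, because $\tau(\ff)>s$. It yields $|\ff|\le|\hh|$, a contradiction. So two of them are disjoint, and $(*)$ with $x=2$ gives
$$g_{s-1}\ge0.15\binom{N-2k}{k-1}\Big/\binom N{k-1}=\Omega(1).$$
By Claim~\ref{sparse}, $g_s\ge(1-r^{-2})q$. Thus $\sum g_i\ge q+\Omega(1)$, contradicting \eqref{tight}.

\subsection{The case of $\ff$ close to the clique}
Here $\mu(\aaa_k)\ge\mu(\aaa_1)-o(1)$. By \eqref{dens}, the ratio $z:=kr/n\ge\frac34-o(1)$ satisfies $z^3\ge1-e^{-z}-o(1)$. Hence $z>0.8$ and $\mu(\aaa_k)\ge1-e^{-0.8}-o(1)>6/11$.

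Put $Y:=[kr-1]$. Let $g=o(1)$ be the proportion of $k$-subsets of $Y$ missing from $\ff$. Let $\lambda$ be the density of $\LL:=\{B\in\binom Y{k-1}:B\cup\{kr\}\in\ff\}$. By (S2) and $|\ff|>|\aaa_k|$,
\begin{equation}\label{gl}
g<\lambda\bigl(1/\mu(\aaa_k)-1\bigr)\le5\lambda/6 .
\end{equation}
If $B\in\LL$, then $Y\setminus B$ has no partition into $r-1$ members of $\ff$. So at least a $\frac1{r-1}$ fraction of its $k$-subsets are missing. Let $E\in\binom Yk$ be random and let $f$ be the density of $\LL$ on $Y\setminus E$. Lemma~\ref{var} applies with $\omega\le(r-1)^{-2}$ and gives
$$\frac\lambda{r-1}\le\E[f1_{E\notin\ff}]\le\lambda g+\frac{\sqrt{\lambda g}}{r-1}.$$
By \eqref{gl}, $gr\ge1-\sqrt{5/6}>0.08$.

Put $x:=\lceil1.1gr\rceil$, $y:=\lceil20gr\rceil=o(r)$ and $X:=[kr-y-1]$. For $0\le i\le y$ define
$$\LL_i:=\Bigl\{B\in\binom X{k-1}:B\cup\{kr-i\}\in\ff\Bigr\}.$$
These families increase with $i$, and $\mu(\LL_0)\ge\lambda\ge1.2g$ by (S2). Counting the missing subsets of $Y$ gives $\sum_{i=1}^y(1-\mu(\LL_i))\le(1+o(1))gr$. Hence $\mu(\LL_x)\ge0.08$ and $\mu(\LL_y)\ge0.9$.

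Take a random $r$-matching of $(k-1)$-sets in $X$. By \eqref{triv}, it has at least $x$ members in $\LL_0$ with probability at least $0.008/r$. By \eqref{conc}, it has fewer than $y$ members in $\LL_x$ with probability $e^{-\Omega(r)}$. So the unions of matchings $B_0,\ldots,B_{y-1}$ with $B_i\in\LL_i$ have density $e^{-o(r)}$. Each such union leaves $k(r-y)-1$ points of $X$. By Lemma~\ref{compl}, one of them is disjoint from an $(r-y)$-matching in $\LL_y$.

Add the point $kr-i$ to $B_i$, and distribute the $r-y$ unused points of $[kr-y]$ among the other $r-y$ sets. As $\ff$ is shifted, this is an $r$-matching in $\ff$. This contradiction completes the proof of Theorem~\ref{main}.\qed

\section{Proof of Theorem \ref{stab}}\label{sec3}

The passage from matchings to tail inequalities through linear programming duality goes back to \cite{AFHRRS}, and is used for fixed $k$ in \cite{CLZ,CSW}. When $k$ is large compared with $s$, the difficulty is to round a fractional matching. We split $[n]$ into two short ends and a long middle part. At the ends a random $k$-set is Poisson, and the rounding problem has bounded dimension. In the middle it is Gaussian, and a Brunn--Minkowski inequality does the rounding.

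A \emph{Poisson sum} is a finite sum $X=\sum_jc_j(\xi_j-\lambda_j)$, where the $\xi_j$ are independent Poisson variables with means $\lambda_j>0$. Write $\lambda(I):=\sum_{j\in I}\lambda_j$ and $\xi(I):=\sum_{j\in I}\xi_j$.

\begin{prop}\label{tail}
Consider a sequence of non-constant Poisson sums $X$, numbers $b\ge0$ such that all $c_j\ge-b$, and numbers $\delta\to\delta_0$. Suppose that $\Pr[X\ge\delta b]\ge1-1/e-o(1)$. Then along a subsequence there are numbers $c>0$ for which one of the following holds.
\begin{itemize}
\item[(a)] For $I=\{j:c_j\ge c\}$ we have $\lambda(I)\to1$ and $\Pr[X\ge\delta b,\ \xi(I)=0]\to0$.
\item[(b)] For $I=\{j:c_j\le-c\}$ we have $\lambda(I)\to\delta_0$ and $\Pr[X\ge\delta b,\ \xi(I)>0]\to0$.
\end{itemize}
\end{prop}

\subsection{The middle part}
Let $\Phi$ be the standard normal distribution function. We need two known results.

\begin{thm*}[Borell \cite{Bo}]
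If $\Gamma$ is a centred Gaussian measure on a Euclidean space and $K,K'$ are $\sigma$-compact sets of positive measure, then $\Phi^{-1}(\Gamma(K+K'))\ge\Phi^{-1}(\Gamma(K))+\Phi^{-1}(\Gamma(K'))$.
\end{thm*}

\begin{thm*}[Sakhanenko \cite{Sak}]
Independent centred variables $Z_1,\ldots,Z_m$ can be coupled with independent centred Gaussians $Z'_i$ of the same variances so that $\E\max_j|\sum_{i\le j}(Z_i-Z_i')|^4\le C_0\sum_i\E Z_i^4$, where $C_0$ is an absolute constant.
\end{thm*}

\begin{lem}\label{mid}
For every $\varepsilon>0$ there is $\theta>0$ with the following property. Let $p\le0.1$, $pN\ge1$ and $|q_i-pN|\le\sqrt{pN}$ for $i\in[r]$. Suppose that the families $\bb_i\subset\binom{[N]}{q_i}$ satisfy $\mu(\bb_i)>2\varepsilon$ and $\sum_i\Phi^{-1}(\mu(\bb_i)-2\varepsilon)>0$. Then there are $B_i\in\bb_i$ with
$$\sum_{i=1}^r\bigl(B_i(m)-q_im/N\bigr)\le\theta r\qquad\text{for all }0\le m\le N.$$
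\end{lem}

\begin{proof}
Let $R$ be a random walk with independent $\mathcal N(0,p(1-p))$ steps. Let $\Gamma$ be the law of the bridge $W(m):=R(m)-\frac mNR(N)$, and put $u_m:=p\min\{m,N-m\}$. We first show that there is $M=M(\varepsilon)$ such that, for each $q=q_i$, a random $q$-set $B$ can be coupled with $W$ so that with probability at least $1-\varepsilon$
\begin{equation}\label{coup}
|B(m)-qm/N-W(m)|\le M(1+u_m)^{1/3}\qquad\text{for all }m.
\end{equation}

Let $S$ contain each point of $[N]$ independently with probability $p$. Going inwards from both ends, cut $[N]$ into intervals of lengths about $2^j/p$, $j=0,1,\ldots$, and apply Sakhanenko's theorem on each interval. In the resulting coupling, the maximum of $|S(m)-\frac mNS(N)-W(m)|$ over $u_m\le2^j$ has $L^2$-norm $O(2^{j/4})$.

Obtain $B$ from $S$ by deleting or adding a random set $D$ of $|S(N)-q|$ points. Given its size, $D$ is a uniform subset of $[N]$, and $\E|D|\le\sqrt{2pN}$. The ratio $(D(m)-|D|m/N)/(N-m)$ is a martingale. By Doob's inequality, for $m_0\le N/2$,
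$$\E\max_{m\le m_0}\bigl(D(m)-|D|m/N\bigr)^2=O\bigl(\E|D|\,m_0/N\bigr)=O(\sqrt{pm_0}).$$
The same holds at the right end. So the maximum of the left side of \eqref{coup} over $u_m\le2^j$ has $L^2$-norm $O(2^{j/4})$. Since $\sum_j2^{j/4-j/3}<\infty$, Markov's inequality gives \eqref{coup}.

Let $K_i$ be the closed set of paths $W$ for which \eqref{coup} holds with $q=q_i$ and some $B\in\bb_i$. Then $\Gamma(K_i)\ge\mu(\bb_i)-\varepsilon$. Put $\varphi(m):=\varepsilon\min\{u_m,u_m^{2/5}\}$. Its squared Cameron--Martin norm is
$$\sum_m\frac{(\varphi(m+1)-\varphi(m))^2}{p(1-p)}\le4\varepsilon^2.$$
So translation by $\varphi$ moves $\Gamma$ by at most $\varepsilon$ in total variation, and the sets $K_i':=K_i+\varphi$ satisfy $\sum_i\Phi^{-1}(\Gamma(K_i'))>0$.

By Borell's theorem, $\Gamma(K_1'+\ldots+K'_{r-1})+\Gamma(-K_r')>1$. Hence there are $W_i\in K_i'$ with $\sum W_i=0$. The corresponding sets $B_i$ satisfy
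$$B_i(m)-q_im/N\le W_i(m)+M(1+u_m)^{1/3}-\varphi(m)\le W_i(m)+\theta,$$
where $\theta=\theta(\varepsilon)$ is finite because $2/5>1/3$. Summing over $i$ proves the lemma.
\end{proof}

\subsection{The two ends}
Fix $\varepsilon\le0.1$ and take $\theta$ from Lemma~\ref{mid}. For a large integer $J=J(\varepsilon)$ put
$$\lambda_L:=\varepsilon-\theta/J,\qquad\lambda_R:=\varepsilon+\theta/J,\qquad\delta:=\delta_0-2\varepsilon.$$
Let $\xi$ be a vector of $2J$ independent Poisson variables, the first $J$ with mean $\lambda_L$ and the others with mean $\lambda_R$. We choose $J$ so that $\theta/J\le\varepsilon^2$ and $\xi$ is within total variation $\varepsilon$ of $2J$ independent Poisson variables of mean $\varepsilon$. This is possible because the distance is $O(\theta/\sqrt{J\varepsilon})$.

Put $h:=\lfloor\varepsilon r\rfloor$. Let $L_0,L_1,\ldots,L_J$ be the first intervals of length $h$ from the left end of $[n]$, and let $R_1,\ldots,R_J$ be the first ones from the right end. The \emph{profile} $y(A)$ lists the sizes of the intersections of $A$ with $L_1,\ldots,L_J,R_1,\ldots,R_J$. For a random $k$-set $A$, these sizes and $|A\cap L_0|$ converge to independent Poisson variables of mean $\varepsilon$.

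Consider the proportion of members of $\ff$ among the $k$-sets that avoid $L_0$ and have profile $y$. After passing to a subsequence, it converges to a limit $f(y)$ for every $y$. By diagonalisation, one subsequence serves all $\varepsilon=1/10,1/11,\ldots$

Take a finite set of profiles that contains $\xi$ with probability at least $1-\varepsilon$. Let $\mathcal D$ consist of its elements with $f(y)>3\varepsilon$. For $y\in\mathcal D$ put $z(y):=\Phi^{-1}(f(y)-3\varepsilon)$. Let $Y_j(y)$ be the total count in $L_1,\ldots,L_j$, and $Y_j'(y)$ the total count in $R_1,\ldots,R_j$.

\begin{cla}\label{lp}
No probability distribution on $\mathcal D$ satisfies
\begin{equation}\label{ineq}
\E z>0\quad\text{and}\quad\E Y_j<j\lambda_L,\quad\E Y_j'>j\lambda_R-\delta\quad\text{for all }j\in[J].
\end{equation}
\end{cla}

\begin{proof}
Otherwise, for large $r$, there are profiles $y^1,\ldots,y^r\in\mathcal D$ whose averages satisfy \eqref{ineq}. Let $\bb_i$ consist of the traces, on the middle interval between $L_J$ and $R_J$, of the members of $\ff$ that avoid $L_0$ and have profile $y^i$. Its density is at least $f(y^i)-o(1)$. Lemma~\ref{mid} applies with $p=k/n$, because $pN$ and the $q_i$ all equal $k-O(1)$. Extend the resulting sets $B_i$ to members $A_i\in\ff$ that avoid $L_0$ and have profile $y^i$. We check that $\Sigma(m):=\sum_iA_i(m)\le m$ for all $m$, which contradicts (S3).

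For $m\in L_0$ we have $\Sigma(m)=0$. For $m\in L_j$ with $j\ge1$ we have $\Sigma(m)\le rj\lambda_L\le jh<m$. For $m\in R_{j+1}$ with $0\le j<J$ we have
$$\Sigma(m)\le kr+\delta r-j\varepsilon r\le n+1-(j+2)\varepsilon r\le m.$$
At $m=(J+1)h$ we have $\Sigma(m)\le r(J\varepsilon-\theta)\le m-\theta r$. At $m=n-Jh$ we have $\Sigma(m)\le kr+\delta r-r(J\varepsilon+\theta)\le m-\theta r$. Between these two points, $\Sigma$ exceeds its linear interpolation by at most $\theta r$, by Lemma~\ref{mid}.
\end{proof}

By Claim~\ref{lp} and the separation theorem, there are $\alpha_j,\beta_j,\sigma\ge0$, not all zero, such that with $b:=\sum\beta_j$
$$T(y):=\sum_j\alpha_j(Y_j-j\lambda_L)-\sum_j\beta_j(Y_j'-j\lambda_R)\ \ge\ \delta b+\sigma z(y)\qquad\text{for all }y\in\mathcal D.$$
Let $\xi_0$ be a further independent Poisson variable. Take its mean $\lambda_0\ge2$ so large that $Z:=(\xi_0-\lambda_0)/\sqrt{\lambda_0}$ satisfies $\Pr[Z\ge-z]\ge\Phi(z)-\varepsilon$ for all $z$. Then $X:=T(\xi)+\sigma Z$ is a non-constant Poisson sum. Its coefficients on $L_1,L_2,\ldots$ are non-negative and non-increasing. Those on $R_1,R_2,\ldots$ lie in $[-b,0]$ and are non-decreasing.

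For $y\in\mathcal D$ we have $f(y)\le4\varepsilon+\Pr[X\ge\delta b\mid\xi=y]$. Consequently, for every set $\mathcal Y$ of profiles,
\begin{equation}\label{dom}
\limsup\Pr[A\in\ff,\ y(A)\in\mathcal Y]\le\Pr[X\ge\delta b,\ \xi\in\mathcal Y]+7\varepsilon .
\end{equation}
Taking all profiles gives $\Pr[X\ge\delta b]\ge1-1/e-7\varepsilon$. Now let $\varepsilon\to0$ and apply Proposition~\ref{tail}.

In case (a) the set $I$ does not contain the index $0$, since $\lambda_0\ge2$. So it corresponds to $L_1,\ldots,L_i$ with $i\varepsilon\to1$. In case (b) it corresponds to $R_1,\ldots,R_i$ with $i\varepsilon\to\delta_0$. The union of these intervals differs from $[s]$, respectively from $[kr,n]$, in a vanishing multiple of $r$ points. A random $k$-set contains a given point with probability at most $1/r$. Thus \eqref{dom} yields \eqref{dich}.\qed

\section{Proof of Proposition \ref{tail}}\label{sec4}

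The proposition is a Poisson counterpart, with stability, of the inequality for identically distributed variables proved in \cite{CSW}. We use the method of moves, which originates in Ling's proof of Samuels' conjecture \cite{L} and was simplified in \cite{HN,MS}. Lemma~\ref{moves}(i) is a form of the Han--Nie inequality \cite{HN}, and Lemma~\ref{one} is a continuous version of the same argument. The reduction in Step~1 and the comparison in Step~2 below adapt ideas from \cite{CSW}. The additional ingredient is Lemma~\ref{moves}(ii).

\begin{lem}\label{moves}
Let $X$ be a Poisson sum with all $c_j\ge-1$, and let $x\ge0$. Suppose that $P:=\Pr[X<x]>0$. Put $\rho:=\E[x-X\mid X<x]$ and $G:=\rho-x\ge0$.
\begin{itemize}
\item[(i)] $P\ge(1-1/\rho)^{\lfloor G\rfloor}\bigl(1-(G-\lfloor G\rfloor)/\rho\bigr)$. In particular, $P\ge(1-1/\rho)^G$ if $\rho>1$.
\item[(ii)] If $x\ge0.458$ and $\rho>2.9$, then $P\ge\exp\bigl(-G/(\rho-0.458)\bigr)$.
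\end{itemize}
\end{lem}

\begin{proof}
Approximate each $\xi_j$ by a binomial variable with the same mean. It then suffices to treat a sum $S$ of independent two-point variables $X_i$ and a threshold $T=\E S+x$. Let $X_i$ take its lower value $u_i$ with probability $q_i$, and the value $u_i+b_i$ otherwise. Put $m_i:=b_i(1-q_i)$ and $\eta:=0.001$. We may assume that each variable is of one of two kinds: \emph{light}, with $m_i\le\eta$, or \emph{heavy}, with $b_i\le1$ and $q_i\le\eta$.

A \emph{move} replaces $X_i$ by $u_i$ and keeps $T$. Denote the new quantities by $S_i,P_i,\rho_i,G_i$, and put $y_i:=\rho_i-\rho$ and $z_i:=G-G_i=m_i-y_i$. By independence,
$$\rho_iP_i-\rho P=\E[(T-S_i)_+-(T-S)_+]\le m_iP_i.$$
Hence
\begin{equation}\label{step}
P\ge P_i(1-z_i/\rho),
\end{equation}
and $z_i\ge0$ since $P\le P_i$. Moreover,
\begin{equation}\label{vid}
V:=\Var(S\mid S<T)=\sum_i\Cov(S,X_i\mid S<T)=\sum_ib_iq_i\frac{P_i}Py_i .
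\end{equation}
So some move has $y_i\ge0$, and then $z_i\le1$. Repeat such moves until the sum is constant. By \eqref{step}, $P\ge\prod(1-z/\rho)$ over some numbers $z\in[0,1]$ with sum $G$. Concavity of $\log(1-z/\rho)$ gives (i).

We prove (ii) by induction on the number of non-constant variables. If there are none, then $P=1$. The function $1/u+1/\log(1-u)$ increases on $(0,1)$ and is less than $0.538$ at $u=1/2.9$. Thus
$$-\log(1-z/\rho)\le z/(\rho-0.538z)\qquad\text{for }0\le z\le1.$$
With (i) and $G\le\rho-0.458$, this gives $P>0.35$. By \eqref{step} and induction, it suffices to find a move such that $y=y_i\ge0$ and $z=z_i$ satisfy
\begin{equation}\label{goal}
\frac{G_i\,y}{\rho+y-0.458}\ge\frac{z(0.538z-0.458)}{\rho-0.538z}.
\end{equation}
This is automatic if $z\le0.85$. So we may assume that every light variable has $y_i<0$.

Let $Z$ be the sum of the heavy variables, and put $\sigma^2:=\Var Z=\sum_{\rm heavy}b_iq_im_i$ and $F(t):=\Pr[S\le t]$. For every $t$,
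$$-\Cov\bigl(Z,(t-S)_+\bigr)\ge\sum_{\rm heavy}b_iq_im_i\Pr[S_i+b_i\le t]\ge\sigma^2(F(t)-\eta)_+ .$$
By the Cauchy--Schwarz inequality, $\E(t-S)_+^2\ge\sigma^2(F(t)-\eta)_+^2$. If $S'$ is an independent copy of $S$, then
$$VP^2=\E\bigl[(S'-S)_+^2\,1_{S'<T}\bigr]\ge\sigma^2\int_0^P(u-\eta)_+^2\,du\ge0.33\sigma^2P^3.$$
Compare this with \eqref{vid} and use \eqref{step}. We find a heavy variable for which, writing $m=m_i$,
\begin{equation}\label{gain}
y\ge0.33\,mP^2/P_i\ge0.33\,mP(1-z/\rho).
\end{equation}
Here $z\le1$ and $P>0.35$, so $y\ge0.075m$ and $z\le0.925$.

Suppose that $z>0.85$. Then $0.06<y<0.15$ and $1-z/\rho\ge0.68$. As $y/m\le1-z$, \eqref{gain} gives $P\le4.5(1-z)$. Since $\rho P=\E(T-S)_+\ge x$, we have $G\ge\rho(1-P)$. Therefore
$$G_i=G-z\ge\rho\bigl(0.325+4.5(z-0.85)\bigr)-z\ge4\rho(z-0.85).$$
The left side of \eqref{goal} is thus at least $0.24(z-0.85)$. The right side is at most $0.538(z-0.85)/2.362<0.23(z-0.85)$. This proves (ii).
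\end{proof}

\begin{lem}\label{one}
Let $X\not\equiv0$ be infinitely divisible, with no negative jumps and $\E X\le0$. If $\Pr[X<0]\le1/e$, then $X$ has the law of $a(\xi-1)$, where $a>0$ and $\xi$ is Poisson with mean $1$.
\end{lem}

\begin{proof}
Tilt the law of $X$ by the factor $e^{-tX}$, $t\ge0$. The tilted law is again infinitely divisible with no negative jumps, and for $t>0$ it has finite variance $\sigma_t^2$. Under this law put
$$P_t:=\Pr[X<0],\quad\rho_t:=\E[-X\mid X<0],\quad V_t:=\Var(X\mid X<0),\quad G_t:=\rho_t+\E X\ge0.$$
Differentiation gives $(\log P_t)'=G_t$, $\rho_t'=V_t$ and $G_t'=V_t-\sigma_t^2$. Also $P_t\to1$ as $t\to\infty$.

An infinitely divisible law with Gaussian variance $v$ and L\'evy measure $\Pi$ satisfies the standard identity
$$\Cov(X,f(X))=v\E f'(X)+\int a\,\E[f(X+a)-f(X)]\,\Pi(da).$$
Apply it to the tilted law and $f(x)=(-x)_+$. The left side is $-P_t(V_t+\rho_tG_t)$, and the right side is at least $-\sigma_t^2P_t$. Hence $\rho_tG_t\le-G_t'$, and
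$$1\le\log\frac1{P_0}=\int_0^\infty G_t\,dt\le\int_0^\infty\frac{-G_t'}{\rho_t}\,dt\le\frac{G_0}{\rho_0}\le1 .$$
So equality holds throughout. Then $\E X=0$ and $\rho_t$ is constant near $0$, which means that $X=-a$ on $\{X<0\}$ for some $a>0$. It follows that $X+a$ is compound Poisson, with mean $a$ and all jumps at least $a$. Its total jump intensity is $-\log P_0=1$, so all jumps equal $a$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{tail}]
\textbf{Step 1: truncation.} For $u>0$ put $\Lambda(u):=\sum_{c_j\le-u}\lambda_j$. Let $\beta$ be the largest $u\in(0,b]$ with $\Lambda(u)\ge\delta$, and let $\beta:=0$ if there is none. Replace each $c_j$ by $\max\{c_j,-\beta\}$. The new sum $X'$ satisfies $X'\ge X-\int_\beta^b\Lambda(u)\,du$. So $X\ge\delta b$ implies $X'\ge\delta\beta$, with strict inequality if $\beta<b$. Since this event has positive probability, $X'$ is not constant.

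It suffices to prove (a), or (b) with $c=\beta$, for $X'$ and $\beta$. So we may assume that either $b=0$, or $I_0:=\{j:c_j=-b\}$ has $\lambda(I_0)\ge\delta$. If $b=0$, go to Step~4. Otherwise rescale so that $b=1$, and write $X=Y+\delta-\zeta$. Here $\zeta$ is a Poisson variable of mean $\delta$ split off from $\xi(I_0)$, and $Y$ is an independent Poisson sum with coefficients at least $-1$. Put $w:=\E Y_+$. Then
\begin{equation}\label{exp}
\Pr[X\ge\delta]=e^{-\delta}\bigl(1-\Pr[Y<0]+\Delta\bigr),\qquad\Delta:=\sum_{j\ge1}\frac{\delta^j}{j!}\Pr[Y\ge j].
\end{equation}
We may assume that $0.458<\delta<0.459$.

\medskip\noindent\textbf{Step 2: $w\le8/9$.} We show that $\Pr[Y<0]-\Delta\ge0.0008w$. We may assume that $w>0$. Apply Lemma~\ref{moves}(i) to $Y$ with $x=0$. Here $\Pr[Y<0]=w/\rho$, and for $\rho\ge1$ the lemma gives $w\ge\lfloor\rho\rfloor(1-1/\rho)^{\lfloor\rho\rfloor}$. The last expression increases with $\rho$, and equals $1/2$ at $\rho=2$ and $8/9$ at $\rho=3$. Hence
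$$\Pr[Y<0]\ge w/2\quad\text{if }w\le\tfrac12,\qquad\Pr[Y<0]\ge w\bigl(1-\sqrt{w/2}\bigr)\quad\text{if }\tfrac12\le w\le\tfrac89.$$
Since $\sum_{j\ge1}\Pr[Y\ge j]\le w$, we have $\Delta\le\delta w$. This settles the case $w\le\frac12$.

For the other case apply Lemma~\ref{moves}(i) to $Y$ with $x=1$. Now $\rho P=1+\E(Y-1)_+\le w+P$. Thus $\rho(1-1/\rho)^\rho\le(\rho-1)P\le8/9$. This forces $\rho\le3$, and then $P\ge4/9$. So $\Pr[Y\ge1]\le5/9$ and
$$\Delta\le\tfrac59\bigl(\delta-\tfrac{\delta^2}2\bigr)+\tfrac{\delta^2}2w\le0.1965+0.1054w.$$
The concave function $w(1-\sqrt{w/2})$ exceeds this bound by at least $0.0008$ at $w=\frac12$ and at $w=\frac89$, and hence between them.

As $e^{-\delta}\to1-1/e$, \eqref{exp} now gives $w\to0$, that is, $\E|Y|\to0$. The variable $Y$ has, up to sign, an independent centred Poisson summand with parameter $\lambda(I_0)-\delta$. So this parameter tends to $0$. Finally,
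$$\Pr[X\ge\delta,\ \xi(I_0)>0]\le\Pr[Y\ge1]+\lambda(I_0)-\delta\to0,$$
which is (b).

\medskip\noindent\textbf{Step 3: $w>8/9$.} Apply Lemma~\ref{moves}(i) to $Y$ with $x=0$. We get $\Pr[Y<0]\ge8/27$, from $\Pr[Y<0]=w/\rho$ if $\rho\le3$, and from $(1-1/\rho)^\rho\ge8/27$ otherwise. So $\E(Y-1)_+\ge w-19/27\ge5/27$, and
$$\E(\delta-X)_+=\delta+\E(Y-\zeta)_+\ge\delta+e^{-\delta}\bigl(\tfrac89+\tfrac5{27}\delta\bigr)>1.07.$$
Since $\Pr[X<\delta]\le1/e+o(1)$, the quantity $\rho:=\E[\delta-X\mid X<\delta]$ exceeds $2.9$. Lemma~\ref{moves}(ii) gives
$$\Pr[X<\delta]\ge\exp\Bigl(-1+\frac{\delta-0.458}{\rho-0.458}\Bigr).$$
As $\delta_0>0.458$, we conclude that $\rho\to\infty$. Before the rescaling, this says that $b/\E(\delta b-X)_+\to0$.

\medskip\noindent\textbf{Step 4: the limit.} We are left with $b=0$ and with the situation of Step~3. Rescale $X$ and $b$ so that
$$\log\E e^{-X}=\sum_j\lambda_j(e^{-c_j}-1+c_j)=1.$$
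Then $\delta(e^b-1-b)\le1$, so $b$ and $\E(\delta b-X)_+$ are bounded. Hence $b\to0$, and $\E e^{-2X}$ is bounded. As $\E X=0$, the sequence is tight.

Let $X_\infty$ be a limit in law. It is infinitely divisible and has no negative jumps. It satisfies $\E X_\infty\le0$, $\E e^{-X_\infty}=e$ and $\Pr[X_\infty<0]\le1/e$. By Lemma~\ref{one}, $X_\infty=a(\xi-1)$.

Put $I:=\{j:c_j\ge a/2\}$. The L\'evy measures converge away from the origin \cite[Theorem~8.7]{Sato}. So $\lambda(I)\to1$ and $\sum_Ic_j\xi_j\to a\xi$ in law. The remainder $X-\sum_Ic_j\xi_j$ is independent of this sum, and therefore tends to $-a$ in probability. This gives (a).
\end{proof}

\section{Conclusion}
Conjectures~\ref{emc} and~\ref{fk} are now known for every $k\ge3$ and every $n\ge k(s+1)$, apart from finitely many values of $s$. For these values, they remain open only when $n<Ck$. We have not proved the full conjectures. Our argument uses compactness and gives no explicit value of $C$, so for small $s$ the explicit ranges of \cite{F13,FK19} are not superseded. The remaining case appears to need a new idea, since Claim~\ref{lp} relies on rounding a probability distribution to a large number of sets.

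\begin{thebibliography}{99}
\bibitem{AFHRRS} N. Alon, P. Frankl, H. Huang, V. R\"odl, A. Ruci\'nski, B. Sudakov, Large matchings in uniform hypergraphs and the conjectures of Erd\H os and Samuels, J. Combin. Theory Ser. A 119 (2012).
\bibitem{BDE} B. Bollob\'as, D. E. Daykin, P. Erd\H os, Sets of independent edges of a hypergraph, Quart. J. Math. Oxford 27 (1976).
\bibitem{Bo} C. Borell, Inequalities of the Brunn--Minkowski type for Gaussian measures, Probab. Theory Related Fields 140 (2008).
\bibitem{CLZ} M. Cao, H. Liu, H. Zhang, A near-optimal linear range for the Erd\H os Matching Conjecture, arXiv:2608.19118.
\bibitem{CSW} C. Chi, S. Sun, Y. Wang, A proof of the Erd\H os Matching Conjecture for large matchings via sharp tail probability for sums of i.i.d. nonnegative random variables, arXiv:2610.16203.
\bibitem{E} P. Erd\H os, A problem on independent $r$-tuples, Ann. Univ. Sci. Budapest. 8 (1965).
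\bibitem{EG} P. Erd\H os, T. Gallai, On maximal paths and circuits of graphs, Acta Math. Acad. Sci. Hungar. 10 (1959).
\bibitem{F13} P. Frankl, Improved bounds for Erd\H os' Matching Conjecture, J. Combin. Theory Ser. A 120 (2013).
\bibitem{F17} P. Frankl, On the maximum number of edges in a hypergraph with given matching number, Discrete Appl. Math. 216 (2017).
\bibitem{FK19} P. Frankl, A. Kupavskii, Two problems on matchings in set families -- in the footsteps of Erd\H os and Kleitman, J. Combin. Theory Ser. B 138 (2019).
\bibitem{FK22} P. Frankl, A. Kupavskii, The Erd\H os Matching Conjecture and concentration inequalities, J. Combin. Theory Ser. B 157 (2022).
\bibitem{HN} Y. Han, Z. Nie, A sharp refinement of Samuels' inequality via cap moves, arXiv:2608.22816.
\bibitem{HM} A. J. W. Hilton, E. C. Milner, Some intersection theorems for systems of finite sets, Quart. J. Math. Oxford 18 (1967).
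\bibitem{Ho} W. Hoeffding, Probability inequalities for sums of bounded random variables, J. Amer. Statist. Assoc. 58 (1963).
\bibitem{KK} D. Kolupaev, A. Kupavskii, Erd\H os Matching Conjecture for almost perfect matchings, Discrete Math. 346 (2023).
\bibitem{L} Z. Ling, On Samuels' conjecture, arXiv:2608.18392.
\bibitem{MS} A. Milojevi\'c, B. Sudakov, Perfect matchings in hypergraphs and Feige's inequality, arXiv:2610.10380.
\bibitem{Mi} T. K. Mishra, Erd\H os Matching (Conjecture) Theorem, arXiv:2602.01471.
\bibitem{Sak} A. I. Sakhanenko, Estimates in the invariance principle, Trudy Inst. Mat. (Novosibirsk) 5 (1985).
\bibitem{Sato} K. Sato, L\'evy Processes and Infinitely Divisible Distributions, Cambridge University Press, 1999.
\end{thebibliography}
\end{document}
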